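# Steenrod's realization problem is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether a graded ring of finite rank is the integral cohomology of a space, or of a finite complex. The same holds for finite unstable algebras over the Steenrod algebra, at every prime. The integral problem for arbitrary spaces is Σ¹₁-complete. For simply connected algebras the two problems behave differently: the mod p problem is decidable, while the integral problem encodes Hilbert's tenth problem over ℚ.

## 1. Introduction

Let k be ℤ or 𝔽ₚ. A *finite algebra* over ℤ is a connected graded-commutative ring that is free of finite rank. A finite algebra over 𝔽ₚ is a connected finite-dimensional unstable algebra over the Steenrod algebra 𝒜. Either is specified by a finite table of structure constants. A space X *realizes* A if H^*(X;k) ≅ A. We call A *1-connected* if A¹ = 0.

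Steenrod [St] asked which algebras are realizable. The main known results are as follows.

- Over ℚ, every 1-connected algebra of finite type is realizable (Quillen [Q]).
- Particular families are settled, notably ℤ[x]/(x³) by Adams [A2] and integral polynomial rings by Andersen and Grodal [AG].
- For general unstable coalgebras C, Blanc [Bl] and Biedermann, Raptis and Stelzer [BRS] constructed infinite obstruction theories. For 1-connected C, the latter express the moduli space ℳ_Top(C) of realizations as the limit of a tower. Stelzer [S] proved nilpotence and completeness theorems for the automorphisms of its stages.
- Stanley and Takeda [ST] and Hu and Stanley [HS] related the realization of Stanley–Reisner rings to graph colouring. Both papers remark that the general problem seems intractable.

Undecidability is known elsewhere in homotopy theory, for example from Anick's work on loop spaces [An]. I know of no earlier undecidability theorem for Steenrod's problem, and no earlier general decision procedure for it. We prove the following.

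**Theorem A.** Fix k = ℤ or 𝔽ₚ. There are a constant d and an algorithm that assigns to each Turing machine a finite algebra A, concentrated in degrees ≤ d, such that:

1. if the machine accepts the empty input, then A is realized by a finite CW complex;
2. if it runs forever, then A is realized by a space;
3. if it rejects, then A is realized by no space.

Hence realizability by a space and realizability by a finite complex are both undecidable.

**Theorem B.** The set of realizable finite algebras over ℤ is Σ¹₁-complete. In particular, no condition on the structure constants expressible in first-order arithmetic characterizes integral cohomology rings.

**Theorem C.**

1. There is an algorithm that decides whether a 1-connected finite algebra over 𝔽ₚ is realizable.
2. There is an algorithm that assigns to each integer polynomial f a 1-connected finite algebra over ℤ which is realizable if and only if f has a rational zero. When it is realizable, a finite simply connected complex realizes it.

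Dually, nonemptiness of ℳ_Top(C) is undecidable for finite unstable coalgebras C, but decidable for 1-connected ones.

A negative solution of Hilbert's tenth problem over ℚ was announced in a 2026 preprint of OpenAI; see [Su] for an account and a refinement. Granting it, Theorem C(2) shows that the integral problem is undecidable even in the simply connected case. None of our theorems depends on that preprint.

**Method.** The higher products μ(x,…,x,m,e) of a realization are the coefficients of noncommutative power series. Relations in the cohomology ring impose arbitrary polynomial equations on these series. The equations always have the zero solution, which corresponds to a formal cochain algebra. The main point is to exclude it, by building into the algebra a fixed piece that forces a triple Massey product to be nonzero in every realization.

## 2. The encoding theorem

We treat three cases together.

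| Case | k | n | δ |
|---|---|---|---|
| I | ℤ | 3 | 0 |
| II | 𝔽ₚ | 3 | 0 |
| III | ℤ | 1 | 100 |

Let R = ℤ⟨⟨x₁,…,xₙ⟩⟩ be the ring of noncommutative power series. A *system* 𝒮 is a finite set of equations

$$\sum_{i,j=0}^r q_{ji}T_jT_i=0,\qquad q_{ji}\in\mathbb Z,\quad q_{00}=0,\quad T_0=1,$$

in unknowns T₁,…,T_r, where r ≥ n. A *solution* is a tuple t₁,…,t_r of series **without constant term** satisfying the equations. We always put t₀ = 1.

In Case III we require each equation to be homogeneous, of degree one or two, and each tᵢ with i ≥ 1 to be an integer multiple of x₁.

Call a square matrix over k *admissible* if its determinant is odd (for k = ℤ) or nonzero (for k = 𝔽ₚ).

**Theorem D.** In each case there is an algorithm assigning to a system 𝒮 a finite algebra A(𝒮). Its top degree is independent of 𝒮, and it is 1-connected in Case III. Moreover:

**(a)** If 𝒮 has a solution in R with tᵢ = xᵢ for 1 ≤ i ≤ n, then A(𝒮) is realizable. If all the tᵢ are polynomials, a finite complex realizes it, and in Case III this complex is simply connected.

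**(b)** If A(𝒮) is realizable, then 𝒮 has a solution in k⟨⟨x₁,…,xₙ⟩⟩ in which the linear coefficients of t₁,…,tₙ form an admissible matrix.

Sections 3–6 prove Theorem D. Section 7 deduces Theorems A, B and C(2). Section 8 independently proves C(1).

## 3. Constructing spaces from cell modules

**Lemma 3.1.** For a connected space X′ and d ≥ 2, there is a map X → X′ that is an isomorphism on Hᵢ(–;k) for i ≤ d, with Hᵢ(X;k) = 0 for i > d.

*Proof.* Take X′ to be a CW complex. Choose a basis of the free k-module of cellular d-boundaries. Lift it to the integral cellular chain group C_{d+1}, and then to π_{d+1}(X′^{(d+1)}, X′^{(d)}), which surjects onto C_{d+1}. Attach the corresponding cells to X′^{(d)}. ∎

Let G be a wedge of n spheres of dimension δ+1, let W be a simply connected finite complex, and put

$$Y=G\times W,\qquad B=H^*(Y;k).$$

Write 𝕊 for the sphere spectrum. Left 𝕊[ΩY]-modules are the same as spectra parametrized over Y. For such a module P put

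$$H^*(P)=H^*(\mathbb S\otimes_{\mathbb S[\Omega Y]}P;\,k).$$

This is a B-module, with a compatible 𝒜-action when k = 𝔽ₚ.

A map S^{j+1} → Y determines an element of augmentation zero in π_j𝕊[ΩY]. For a loop g, this element is g − 1. We use the same letter for a sphere, this element, and a chosen dual cohomology class. The spheres of G are x₁,…,xₙ.

For δ > 0 put Ŝ = 𝕊[ΩG]. For δ = 0 let Ŝ be the free associative ring spectrum on x₁,…,xₙ, completed by word length. It is a product of copies of 𝕊 indexed by words, and π₀Ŝ = R. Since π₁G is free, the units 1+xᵢ define a ring map 𝕊[ΩG] → Ŝ. Moreover

$$\mathbb S\otimes_{\mathbb S[\Omega G]}\hat S=\operatorname{cofib}\big((x_1,\dots,x_n):\hat S^{\,n}\to \hat S\big)\simeq\mathbb S,$$

because every nonempty word has a unique first letter.

In either case put ℛ = Ŝ ⊗ 𝕊[ΩW]. Then H^*(ℛ) = k. A *j-cell* of an ℛ-module is a copy of Σʲℛ. We use the same letter for a cell and its dual cohomology class.

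**Lemma 3.2.** A map f of modules that is zero on H^* determines an extension class e(f), represented by the cohomology of its cone. This class is additive in f, and:

1. it vanishes if f is a composite of two maps that are zero on H^*;
2. if f: Σʲℛ → ℛ comes from a sphere S^{j+1} → Y, then β ∈ B^{j+1} sends the bottom class of the cone to ±⟨β,[S^{j+1}]⟩ times the top class;
3. if f is induced from a map of ordinary spectra, then B^{>0} acts trivially on the cohomology of the cone.

The signs, including those introduced by suspension, depend only on dimensions.

*Proof.* Additivity and (1) are the formal properties of Adams's e-invariant [A3, §3]. For (2), we may work over 𝕊[ΩY], since 𝕊[ΩY] → ℛ is an isomorphism on H^*. The cone is then the pushforward of the constant sphere spectrum over S^{j+1}. Its cohomology is the B-module H^*(S^{j+1}). In (3), the cone is likewise pushed forward from a point. ∎

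For a B-module M, write B ⋉ Σᴺ M for the square-zero extension.

**Lemma 3.3.** Let P be a finite cell ℛ-module with cells in dimensions 0,…,d and with H^*(P) free over k. Suppose dim Y ≤ d and N ≥ 2d+4. Then B ⋉ Σᴺ H^*(P) is realizable. If P is instead a finite cell 𝕊[ΩY]-module, the algebra is realized by attaching finitely many cells of dimensions N,…,N+d to Y.

*Proof.* Let X′ → Y be the fibration with section obtained by applying Ω^∞ fibrewise to ΣᴺP. The counit Σ^∞Ω^∞ΣᴺP → ΣᴺP is fibrewise (2N−1)-connected. Therefore H^*(X′,Y) ≅ Σᴺ H^*(P) in degrees below 2N−1, compatibly with the actions of B and 𝒜. Apply Lemma 3.1 in degree N+d.

For the second statement, build a space retracting onto Y one cell at a time. At each stage the homotopy fibre of the retraction is (N−1)-connected. By Freudenthal's theorem, the next stable attaching class comes from a homotopy class in that fibre. ∎

## 4. The algebra A(𝒮)

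### 4.1. Fixed data

Sections 5 and 6 supply the following data, independent of 𝒮.

- A 2-connected finite complex W₀ with torsion-free homology.
- A sphere a: S^α → W₀ with α ≥ 5 odd, and a class a ∈ H^α(W₀) taking the value 1 on it.
- A finite cell module L over 𝕊[Ω(G×W₀)], with cells in nonnegative dimensions. It contains the subcomplex L₀ consisting of a 0-cell m and cells s₁,…,sₙ, where sᵢ is attached along xᵢa·m.

They have these properties: H^*(L) is k-free and surjects onto H^*(L₀), and

$$H^0(L)=k\,m,\qquad H^{1+\delta}(L)=H^{1+2\delta}(L)=0,\qquad ma=0.$$

Their essential further property is Proposition 4.1 below.

### 4.2. The base

Fix an even integer ℓ > 1000 + dim W₀ + 2 dim L and put Δ = 5ℓ+2+2δ. In Case II choose ℓ so that 𝒜 has no indecomposable of degree Δ.

Wedge onto W₀ spheres e₀,…,e_r, f₀,…,f_r, g₁,…,gₙ of the following odd dimensions, where i ≥ 1:

$$|e_i|=\ell+1,\quad |f_i|=4\ell+1,\quad |e_0|=\ell+1+\delta,\quad |f_0|=4\ell+1+\delta,\quad |g_i|=\Delta-\delta-\alpha .$$

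Let Λ be the lattice of integer matrices (λ_{ji}), 0 ≤ i,j ≤ r, such that λ_{0i} = λ_{i0} for all i, and Σ q_{ji}λ_{ji} = 0 for each equation of 𝒮. Compute a basis of Λ. In Case III take it homogeneous for the grading by the number of nonzero indices among i and j.

For each basis element attach a cell along the sum of Whitehead products

$$\sum_{i,j}\lambda_{ji}[f_j,e_i]+\sum_{i=1}^n\lambda_{0i}[g_i,a].$$

Call the result W. On this cell, eᵢf_j and agᵢ take the values λ_{ji} and λ_{0i}, up to a common sign. Hence in B we have

$$e_if_0=e_0f_i,\qquad \sum q_{ji}\,e_if_j=0,\qquad ag_i=e_if_0\quad(1\le i\le n).\tag{1}$$

Since Λ is a direct summand of the lattice of all matrices, the products eᵢf_j span the classes dual to the new cells. So B is generated by H^*(W₀) and the classes xᵢ, eᵢ, f_j, gᵢ. All these generators have degree less than Δ.

Whitehead products become commutators in π_*𝕊[ΩW]. Therefore, in π_*ℛ,

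$$\sum_{i,j}\lambda_{ji}(f_je_i-e_if_j)+\sum_{i=1}^n\lambda_{0i}(g_ia-ag_i)=0.\tag{2}$$

This holds for λ ∈ Λ, and hence for combinations of such matrices with coefficients in π_*Ŝ. The series we use as coefficients commute with a, eᵢ, f_j and gᵢ.

### 4.3. The module

Let t be any solution of 𝒮 in R, for example t₁ = … = t_r = 0. We build an ℛ-module V(t) in three layers. Start with a 0-cell m and attach the following middle cells.

| Cell | Attaching class |
|---|---|
| sᵢ (1 ≤ i ≤ n) | tᵢa·m |
| ε | (Σᵢ tᵢeᵢ)·m, summed over 0 ≤ i ≤ r |
| φ_j (0 ≤ j ≤ r) | f_j·m |
| γᵢ (1 ≤ i ≤ n) | gᵢ·m |

Consider the following homotopy class of the sum of the middle cells:

$$\sum_j t_jf_j\cdot\varepsilon+\sum_{i=1}^n g_i\cdot s_i-\sum_{i,j}t_jt_ie_i\cdot\varphi_j-\sum_{i=1}^n t_ia\cdot\gamma_i .$$

Its boundary in the cell m is the left side of (2) with λ_{ji} = t_jtᵢ. This matrix lies in R⊗Λ because t is a solution. So the boundary vanishes, and the class lifts to the complex built so far. Attach a Δ-cell τ along any lift. This defines V(t).

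By Lemma 3.2, the only nonzero products of a cell class with a generator of B are

$$me_0=\pm\varepsilon,\quad mf_j=\pm\varphi_j,\quad mg_i=\pm\gamma_i,\quad \varepsilon f_0=\pm\tau,\quad s_ig_i=\pm\tau,\quad \varphi_0e_0=\pm\tau.\tag{3}$$

Here we use that no generator has degree Δ, so none takes m directly to τ.

In Case II the 𝒜-action on H^*(V(t)) is trivial. Indeed, all the displayed attaching coefficients become null in 𝕊, so no operation connects adjacent layers. Every operation of degree Δ is decomposable, so none connects m to τ.

Thus **H^*(V(t)) does not depend on t**. Neither does its restriction to the cells m and sᵢ, whose cohomology is the trivial module H^*(L₀). Fix an odd N ≥ 2(Δ+δ+1)+4, and define

$$M=H^*(L)\times_{H^*(L_0)}H^*(V(0)),\qquad A(\mathcal S)=B\ltimes\Sigma^N M.$$

Here B acts on H^*(L) by restriction to G×W₀. In Case II, the instability conditions on ΣᴺM hold for degree reasons.

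The structure constants of A(𝒮) are computable from Λ, the formulas (3), and finitely many data independent of 𝒮. We identify Mʲ with A(𝒮)^{N+j}.

**Proof of Theorem D(a).** If tᵢ = xᵢ for i ≤ n, then V(t) contains L₀. Extend the scalars of L to ℛ and form P = L ∪_{L₀} V(t). By Mayer–Vietoris, H^*(P) = M. Apply Lemma 3.3. If the tᵢ are polynomials, the whole construction takes place over 𝕊[ΩY], so the second part of that lemma applies. ∎

### 4.4. Recovering a solution

Suppose X realizes A = A(𝒮). Since A is k-free, Kadeishvili's theorem [K] gives it a minimal A∞-structure. This consists of operations μ_j of degree 2−j, for j ≥ 2. Up to sign, μ₂ is the product, and μ₃ represents the triple Massey product whenever that is defined. In the bar sign convention, the Stasheff identities have no signs on inputs of odd degree:

$$\sum \mu\big(z_1,\dots,z_{i-1},\mu(z_i,\dots,z_j),z_{j+1},\dots,z_l\big)=0.\tag{4}$$

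Every input to which we apply (4) has odd degree.

**Proposition 4.1.** In every realization of A(𝒮), the sᵢ-coordinates of the classes μ₃(x_j,m,a) form an admissible n×n matrix.

We prove this in Sections 5 and 6.

**Proof of Theorem D(b).** For a word ω in the xᵢ, write μ(ω,…) for the operation whose first inputs are the letters of ω. Let subscripts ε and τ denote coordinates. Define the series

$$E_i=\sum_\omega\mu(\omega,m,e_i)_\varepsilon\,\omega,\qquad F_j=\sum_\omega\mu(\omega,\varepsilon,f_j)_\tau\,\omega,\qquad J(\beta)=\sum_\omega\mu(\omega,m,\beta)_\tau\,\omega .$$

The series J(β) is linear in β ∈ B. By (3), E₀ and F₀ have constant terms ±1, and the other Eᵢ and F_j have constant term zero.

In Case III, degrees force E₀ and F₀ to be constants and the other Eᵢ and F_j to be integer multiples of x₁. In that case only words of length at most two contribute below.

Take the τ-coordinate of (4) on the inputs (ω,m,eᵢ,f_j), and consider the possible inner operations.

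- An inner operation on x's alone vanishes. For δ = 0 this is because A² = 0. In Case III it is because x₁² = 0.
- An inner operation ending at m vanishes, because M^{1+δ} = M^{1+2δ} = 0.
- An inner operation ending at eᵢ is a multiple of ε, for degree reasons.
- An inner operation containing m, eᵢ and f_j contributes nothing, because M^{Δ−1−δ} = M^{Δ−1−2δ} = 0.
- The only remaining inner operation is μ₂(eᵢ,f_j).

Summing over ω gives

$$F_jE_i=\pm J(e_if_j),\tag{5}$$

with a sign independent of i and j.

Put tᵢ = EᵢE₀⁻¹. The first relation in (1) gives F₀Eᵢ = FᵢE₀, so Fᵢ = F₀tᵢ. Hence F_jEᵢ = F₀t_jtᵢE₀. The second relation in (1) now says that t solves 𝒮.

Finally apply (4) to (x_j,m,a,gᵢ). We have x_jm = ma = 0, and μ₃(m,a,gᵢ) lies in M^{Δ−1−δ} = 0. Therefore

$$\mu_3(x_j,m,ag_i)=\pm\mu_3(x_j,m,a)\,g_i .$$

By (1) and (5), the τ-coordinate of the left side is, up to sign, the coefficient of x_j in tᵢ. By (3), that of the right side is, up to sign, the sᵢ-coordinate of μ₃(x_j,m,a). The signs are independent of i and j, so Proposition 4.1 completes the proof. ∎

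## 5. The fixed data over ℤ

### 5.1. A ring that forces a Massey product

Let P = ℂP², with homology generators p₂ and p₄. Both 6-cells of P∧P are attached by η. So there is a map γ: S⁶ → P∧P with Hurewicz image p₂⊗p₄ + p₄⊗p₂. Let Q be its cone. The reduced homology of Q is free on classes q₄, q₆, q₈.

The composite

$$P\wedge S^6\xrightarrow{1\wedge\gamma}P\wedge P\wedge P\longrightarrow Q\wedge P$$

sends the two homology generators to q₄⊗p₄ + q₆⊗p₂ and −q₆⊗p₄ + q₈⊗p₂. Suspend it, and compose with the Whitehead product ΣQ∧P → ΣQ∨ΣP, whose cone is ΣQ×ΣP.

Since π₁₀(S⁶) = 0, the Hopf class ν: S⁹ → S⁶ extends over Σ⁷P = S⁹∪e¹¹. Let W₀ be the cone of the sum of these two maps,

$$\Sigma^7P\longrightarrow\Sigma Q\vee\Sigma P\vee S^6 .$$

Its reduced cohomology is free on the following classes.

| Class | a | a′ | a″ | b | b′ | c | u | w |
|---|---|---|---|---|---|---|---|---|
| Degree | 5 | 7 | 9 | 3 | 5 | 6 | 10 | 12 |

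The classes a, a′, a″ come from ΣQ, the classes b, b′ from ΣP, and c from S⁶. The map W₀ → ΣQ×ΣP gives

$$ab'=\pm u,\quad a'b=\pm u,\quad a'b'=\pm w,\quad a''b=\pm w,\quad a^2=aa'=0 .$$

Also ab = ac = 0 for degree reasons. Modulo 2 we have c² = Sq²Sq⁴c = Sq²u = w. So c² is an odd multiple of w.

**Lemma 5.1.** Suppose H^*(X;ℤ) is torsion-free and agrees through degree 12 with H^*(W₀) or H^*(G×W₀). Then ⟨a,b,a⟩ consists of a single class χ(X)w, and χ(X) is odd.

*Proof.* The indeterminacy is a·H⁷, which is zero both integrally and modulo 2.

Work modulo 2. The odd Steenrod squares vanish because there is no torsion. If classes xᵢ of degree one are present, divide by the ideal they generate. This ideal is 𝒜-stable and is zero in degree 12. We then obtain successively:

- from w = c² = Sq²Sq⁴c, that Sq²u = w;
- from w = Sq²(ab′) = (Sq²a)b′, that Sq²a = a′;
- from 0 = Sq²(ab) = u + a·Sq²b, that Sq²b is b′ or b′+a;
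- from 0 = Sq⁴(ab) = (Sq⁴a)b + a′·Sq²b, that (Sq⁴a)b = w.

Now choose cocycles a and b, and a cochain h with dh = ab. Hirsch's formula [Hi] states that (ab)∪₁a = a(b∪₁a) + (a∪₁a)b. Hence

$$d(h\cup_1a)=ha+a(h+b\cup_1a)+(a\cup_1a)b .$$

Since d(h + b∪₁a) = ba, the first two terms on the right represent ⟨a,b,a⟩. The last represents (Sq⁴a)b = w. ∎

In particular, no rationally formal space realizes H^*(W₀;ℤ).

### 5.2. The module L

The subcomplex ΣQ∨ΣP∨S⁶ is rationally a wedge of spheres. Choose spheres a, a′, a″, b, b′, c in it whose Hurewicz images are nonzero multiples of the corresponding dual basis elements. For a, b and c use the bottom cells, so that the multiple is 1. Thus α = 5.

The resulting elements of π_*𝕊[ΩW₀] have degrees 4, 6, 8, 2, 4, 5 respectively. Write c² = jw in cohomology.

**Lemma 5.2.** These six elements satisfy a noncommutative relation ρ = 0 of degree 10, with integer coefficients, with the following properties. For some integer λ ≠ 0, the coefficient of cc is ±λj and that of aba is ±λχ(W₀). The words aa′ and a′a do not occur.

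*Proof.* The algebra π_*𝕊[ΩW₀]⊗ℚ = H_*(ΩW₀;ℚ) is the homology of the cobar construction on the minimal A∞-coalgebra H_*(W₀;ℚ) [A1, K]. This is a free algebra on eight generators, with differential dual to the operations μ.

The boundary ∂w has degree 10. It cannot involve u, which has degree 9, because no generator has degree 1. Its coefficient on cc is ±j, and its coefficient on aba is ±χ(W₀). None of its quadratic words contains a.

Each of our six spheres is represented by a nonzero multiple of the corresponding generator plus decomposables. Rewrite ∂w in terms of these cycles. This rescales the quadratic coefficients and leaves that of cc unchanged. It also leaves the coefficient of aba unchanged: a cubic word obtained by substituting into a quadratic word begins or ends with a letter of that word, and that letter is not a.

Finally multiply by an integer λ that clears denominators and kills the remaining torsion class. ∎

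Let I = {b, b′, c, a′, a″, ba, aa, b′a}. Every word of degree 10 other than a′a ends in exactly one member of I, with a nonempty prefix. So we may write

$$\rho=\sum_{h\in I}\rho_h\,h$$

with each ρ_h of positive degree.

Build L from L₀ as follows. For each h ∈ I attach a cell y_h along h·m. Then attach cells ζ and v₁,…,vₙ along lifts of

$$\sum_{h\in I}\rho_h\cdot y_h\qquad\text{and}\qquad x_i\cdot y_{ba}-b\cdot s_i$$

respectively. The lifts exist because ρ = 0 and xᵢba = bxᵢa.

The cells y_h have dimensions 3, 5, 6, 7, 9, 7, 9, 9. The cells sᵢ, vᵢ and ζ have dimensions 5+δ, 8+δ and 12. The properties listed in §4.1 follow from these dimensions and Lemma 3.2.

That lemma also gives mc = ±y_c and y_c·c = ±λjζ. Therefore mw = ±λζ. The group M⁷ has basis y_{ba}, y_{a′}, and

$$y_{ba}\,a=\pm\lambda\chi(W_0)\zeta,\qquad y_{a'}\,a=0,\qquad x_i\,y_{ba}=\pm v_i,\qquad x_i\,y_{a'}=0.$$

Finally sᵢb = ±vᵢ and y_{b′}b = 0.

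**Proof of Proposition 4.1 for k = ℤ.** Let κ ∈ ℤ be the y_{ba}-coordinate of μ₃(m,a,b). Since ma = ab = 0, identity (4) on (m,a,b,a) gives

$$\mu_3(m,a,b)\,a=\pm m\,\mu_3(a,b,a).$$

Thus κλχ(W₀) = ±λχ(X). By Lemma 5.1, κ is odd.

Identity (4) on (x_j,m,a,b) gives

$$\mu_3(x_j,m,a)\,b=\pm x_j\,\mu_3(m,a,b)=\pm\kappa v_j .$$

So the matrix in question is diagonal, with odd diagonal entries ±κ. ∎

## 6. The fixed data over 𝔽ₚ

We use the following notation.

| | Operations θ_j | Θ | D = deg Θ | ξ ∈ π_{D−2}𝕊 |
|---|---|---|---|---|
| p = 2 | Sq¹, Sq², Sq⁴, Sq⁸ | Sq¹⁶ | 16 | σ² |
| p odd | β, P¹ | Pᵖ | 2p(p−1) | β₁ |

We need two classical facts.

**(i)** (Adams [A2], Liulevicius [Li].) There are stable secondary operations Φ_l, associated with relations Σ_j η_{lj}θ_j = 0, and elements ω_l ∈ 𝒜, such that

$$\Theta z=\sum_l\omega_l\Phi_l(z)$$

modulo the total indeterminacy, whenever all θ_jz vanish. The elements η_{lj} and ω_l have positive degree.

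**(ii)** There is a spectrum Z = S⁰ ∪_ξ e^{D−1} ∪_p e^D on whose bottom class Θ is nonzero.

To see (ii), recall from [Ra] that ξ has order p and is detected in Ext² by h₃² or b₀. The product of that class with the Bockstein class is nonzero in Ext³. So an extension of ξ over the Moore spectrum has Adams filtration one, and Θ is the only operation that can detect it.

Call the cells of Z m, y, ζ. Since 𝒜 has no indecomposable of degree D−1, every operation of degree strictly between 0 and D kills m in H^*(Z).

Let C be a finite D-skeleton of the fibre of 𝕊 → Hℤ, with cells in dimensions 1,…,D. Then ξ factors as

$$S^{D-2}\xrightarrow{\ \psi\ }C\xrightarrow{\ \pi\ }\mathbb S.$$

Both maps are zero in mod p cohomology. This is clear for π. If it failed for ψ, a primary operation would detect ξ.

Put α = D+3 and W₀ = S^α. Then 𝒜 acts trivially on B, since ΣY is a wedge of spheres. Regard ordinary spectra as modules by extension of scalars. Build L from Z ∪_m L₀ by attaching, for each i = 1,…,n:

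- a copy Cᵢ of ΣC, along xᵢπ·m;
- a D-cell vᵢ, along a lift of xᵢ·y − ψ·Cᵢ;
- a copy C′ᵢ of Σ^{α+1}C, along a lift of a·Cᵢ − π·sᵢ.

The lifts exist because πψ = ξ, and because xᵢ, a and maps of ordinary spectra commute with one another.

The bottom layer of L is m. The middle layer consists of y, the sᵢ and the Cᵢ. The top layer consists of ζ, the vᵢ and the C′ᵢ. The maps between layers are zero in mod p cohomology. The cohomology of Cᵢ lies in degrees 2,…,D+1, and that of C′ᵢ in degrees at least α+2.

These dimensions and Lemma 3.2 give the following statements, and with them the properties listed in §4.1.

1. M¹ = M^{α−1} = 0, and M^α has basis s₁,…,sₙ.
2. xᵢm = am = θ_jm = 0.
3. For 2 ≤ q < D−1, multiplication by a is injective on M^q, since it carries the classes of Cᵢ to those of C′ᵢ. Also xᵢM^{q+α−1} = 0, since that group lies in the top layer.
4. For z ∈ M^{D−1}, we have xᵢz = ±z_y vᵢ, where z_y is the y-coordinate of z.

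**Proof of Proposition 4.1 for k = 𝔽ₚ.** Let X be a realization and let 0 ≠ x ∈ H¹(X). It suffices to show that ⟨x,m,a⟩ ≠ 0. By statements 1 and 2, this Massey product has no indeterminacy.

Since H²(X;𝔽ₚ) = 0, the class x lifts to a map from X to K(ℤₚ,1), the p-completed circle. Put H = H𝔽ₚ, and let 𝕊ₚ be the p-complete sphere. We obtain maps between constant parametrized spectra over X,

$$\Sigma^{-1}\mathbb S\xrightarrow{\ x\ }\mathbb S_p\xrightarrow{\ m\ }\Sigma^NH .$$

Both θ_j and multiplication by a are graded self-maps of H over X. They commute up to sign by the Cartan formula, because 𝒜 acts trivially on a. The Toda bracket ⟨a,m,x⟩ is the Massey product above, up to sign.

Choose nullhomotopies of m∘x and of each θ_j∘m. They determine elements

$$\kappa_j\in\langle\theta_j,m,x\rangle\subset M^{|\theta_j|},\qquad z_l\in\Phi_l(m)=\langle\eta_l,\theta,m\rangle .$$

The juggling formula for Toda brackets, with these same nullhomotopies, gives

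$$x\,z_l=\pm\sum_j\eta_{lj}\kappa_j.\tag{6}$$

Apply the 𝒜-linear restriction M → H^*(Z) to the formula in (i) for Θm. The indeterminacy restricts to zero, while Θm does not. So some z_l has nonzero y-coordinate. By statement 4, x·z_l ≠ 0. By (6), some κ_j is nonzero.

Since M¹ = 0, this j has |θ_j| ≥ 2. Statement 3 gives aκ_j ≠ 0. Up to sign, both aκ_j and θ_j⟨a,m,x⟩ belong to ⟨aθ_j,m,x⟩. The indeterminacy of that bracket is

$$a\theta_jM^0+xM^{|\theta_j|+\alpha-1}=0 .$$

Hence θ_j⟨a,m,x⟩ ≠ 0, and so ⟨a,m,x⟩ ≠ 0. ∎

This completes the proof of Theorem D.

## 7. Undecidability

In Cases I and II write x, y, z for x₁, x₂, x₃. Consider a finite set of polynomial equations in x, y, z and some unknown series. Assume that the equations have integer coefficients and no constant terms, and that the unknowns range over series without constant term.

Replace x, y, z by T₁, T₂, T₃, and introduce new unknowns for subproducts. This produces a system 𝒮. Let K be ℚ in Case I and 𝔽ₚ in Case II. For the original equations, Theorem D gives

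$$\text{solvable in }\mathbb Z\langle\langle x,y,z\rangle\rangle\ \Longrightarrow\ A(\mathcal S)\text{ realizable}\ \Longrightarrow\ \text{solvable in }K\langle\langle x,y,z\rangle\rangle .\tag{7}$$

For the second implication, note that the substitution xᵢ ↦ tᵢ has invertible linear part. It is therefore an automorphism of K⟨⟨x,y,z⟩⟩, and we apply its inverse to the solution.

### Proof of Theorem A

Simulate the Turing machine by a deterministic queue automaton on the letters x and y whose queue is never empty. A transition (q,l) → (q′,ω) removes the first letter l, appends the word ω, and changes the state from q to q′. The accepting and rejecting states have no transitions.

Add z as a padding letter. Append zz to the initial word and to every word ω. On reading z, the automaton keeps its state and appends zz. The outcome of the computation is unchanged, but now every step lengthens the queue.

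Let (q₀,ω₀) be the initial configuration. Impose the equations

$$U_q=\sum_{l\in\{x,y,z\}} l\,U_{q,l}\quad(q\text{ nonhalting}),\qquad U_{q'}=[q'=q_0]\,\omega_0+\sum_{(q,l)\to(q',\omega)}U_{q,l}\,\omega ,$$

where the bracket is 1 if q′ = q₀ and 0 otherwise.

By induction on word length, these have exactly one solution over any coefficient ring. In it, U_q is the sum of the queue contents at the times when the state is q. These words have distinct lengths, so they do not cancel.

Now add the equation U_reject = 0. If the machine accepts, there is a polynomial solution over ℤ. If it runs forever, there is a power series solution over ℤ. If it rejects, there is no solution over K. Apply (7) and Theorem D(a). ∎

**Corollary 7.1.** Over ℤ and over each 𝔽ₚ, some realizable finite algebra is realized by no finite complex.

*Proof.* By enumerating finite simplicial complexes, we can enumerate the machines whose algebra has a finite realization. The set of machines that do not reject is not recursively enumerable. ∎

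**Corollary 7.2.** In some fixed dimension, it is undecidable whether a ring satisfying Poincaré duality is the integral cohomology of a closed smooth manifold.

*Proof.* Replace the algebra A of Theorem A by its square-zero extension by the dual module, placed so that duality holds in dimension 2d+3. If the machine accepts, embed the finite realization of A, which has dimension at most d, in ℝ^{2d+4}. The boundary of a smooth regular neighbourhood realizes the new ring. Conversely, Lemma 3.1 turns any realization of the new ring into a realization of A. No algorithm separates accepting machines from rejecting ones. ∎

### Proof of Theorem B

**Lemma 7.3.** Suppose we are given a computable sequence of integer polynomial equations in commuting unknowns c₀, c₁, …. One can compute a finite set of power series equations as above which, for every commutative ring K, is solvable in K⟨⟨x,y,z⟩⟩ if and only if the sequence has a simultaneous solution in K.

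*Proof.* After introducing auxiliary unknowns, we may assume that c₀ = 1 and that every other equation has the form

$$c_{i_1}c_{j_1}+c_{i_2}c_{j_2}=c_{i_3}c_{j_3}.$$

The equations xF = Fx and F = x + xF′ say exactly that F = Σ cᵢx^{i+1} with c₀ = 1.

We use a machine with two stacks over the alphabet {x,y}. Such machines simulate Turing machines. Write the stack contents as a word u·zz·v, with the tops of the stacks at the two ends. Choose a machine with three starting states q₁, q₂, q₃ that behaves as follows. Started in q_s on any word u·zz·v, it computes the equation whose number is the length of u. It then halts with stack contents x^{i_s+1}·zz·x^{j_s+1}.

For each state q introduce unknowns with U_q = Σ_l l·U_{q,l} = Σ_l U′_{q,l}·l. Impose one further equation for each state:

- If q pushes l on the left stack and passes to q′, impose U_q = U_{q′,l}.
- If q pops the left stack, passing to q_x or q_y according to the letter read, or to q_z if the stack is empty, impose U_q = xU_{q_x} + yU_{q_y} + zU_{q_z,z}.
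- For the right stack, impose the mirror images of these equations.
- If q halts, impose U_q = F·zz·F.

In any solution, the coefficient of the current word in the series of the current state is constant along a computation. So if the computation ends at x^{i+1}·zz·x^{j+1}, that coefficient is cᵢc_j.

Conversely, given F, assign these coefficients to all configurations whose computations end in that way. Assign zero to all other words. This satisfies all the equations so far.

Therefore the final equation U_{q₁} + U_{q₂} = U_{q₃} expresses exactly the given sequence. ∎

Deciding whether a computable tree of finite sequences of natural numbers has an infinite path is Σ¹₁-complete [Ro, Ch. 16]. We reduce this problem to realizability by means of a recurrence condition, in the spirit of Harel [Har].

Code a sequence (n₀,n₁,…) by the binary sequence 0^{n₀}1 0^{n₁}1 ⋯. Introduce unknowns bᵢ and hᵢ, and impose the following computable set of equations.

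- bᵢ² = bᵢ.
- For each finite sequence outside the tree, (bᵢ) does not begin with its code. This is the vanishing of a product of factors bᵢ and 1−bᵢ.
- hᵢ is a sum of four squares of new unknowns.
- (1−bᵢ)(hᵢ − h_{i+1} − 1) = 0.

In a rational solution the hᵢ are nonnegative, so the last equations force infinitely many bᵢ to equal 1. Then (bᵢ) codes an infinite path. Conversely, a path gives an integer solution: take hᵢ to be the distance to the next 1, and use Lagrange's four-square theorem. Lemma 7.3 and (7) now prove Σ¹₁-hardness.

It remains to see that realizability is Σ¹₁. If X realizes a finite algebra, then its homology is finitely generated and free [Hat, 3F.12]. A countable simplicial subset of its singular complex therefore has the same homology, and so the same cohomology ring.

Thus A is realizable if and only if there exist a countable simplicial set, cycles forming a basis of its homology, and dual cocycles whose cup products take the prescribed values on those cycles. The conditions on these data are arithmetical. ∎

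### Proof of Theorem C(2)

The polynomial z²+z+2 has a root in the 2-adic integers but none in ℚ. So an element v ∈ ℤ₍₂₎ is nonzero if and only if vy = z²+z+2 is solvable in ℤ₍₂₎.

Write the variables of f with a common denominator v, and add this equation. We obtain equations that are solvable in ℤ₍₂₎ exactly when f has a rational zero. Reduce their degrees to at most two by adding unknowns. Homogenize them with a new unknown T₂. Finally add two further unknowns and the equation

$$T_1=T_2+2T_3.$$

This is a system 𝒮 for Case III. Its solutions are the tuples tᵢ = cᵢx₁, where (cᵢ) is an integer solution of the same equations.

A solution in ℤ₍₂₎ gives an integer solution with c₂ odd. We can then choose c₃ so that c₁ = 1, and Theorem D(a) applies. Conversely, a realization gives an integer solution with c₁ odd, by Theorem D(b). Then c₂ is odd, and dividing by c₂ gives a solution in ℤ₍₂₎. ∎

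## 8. A decision procedure in the simply connected mod p case

We prove Theorem C(1). The use of nilpotent simplicial groups as algebraic models follows Wilkerson [W]. All cohomology in this section has coefficients in 𝔽ₚ.

Let A be 1-connected with top degree d ≥ 2, and choose a homogeneous basis of A^{>0}. For each basis element β take a generator g_β of simplicial degree |β|−1.

A *free model* is a simplicial pro-p group G such that:

- in each degree it is free on the g_β and their degeneracies;
- dᵢg_β = 1 for i > 0;
- d₀g_β lies in the Frattini subgroup ΦG.

A *nilpotent model* is defined in the same way, using free nilpotent pro-p groups of class c = 2^{d+5}.

Write BG for the classifying space of the underlying discrete simplicial group. The normalized complex of G/ΦG has basis g_β and zero differential. The fundamental classes of B(G/ΦG) therefore define a linear map

$$\iota:A\to H^*(BG).$$

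Call a model *good* if ι preserves products and Steenrod operations in degrees ≤ d.

**Step 1: comparison of the two kinds of model.** Curtis [Cu] proved that if E is a connected simplicial free abelian group, then πᵢLieˢ(E) = 0 for i < log₂ s. The same holds for degreewise finitely generated free ℤₚ-modules, because every chain complex of such modules is induced from ℤ.

For a free model G, the quotients of the closed lower central series Γ_sG are Lieˢ(G^{ab}). Passing to the inverse limit, we see that the connectivity of Γ_sG tends to infinity with s, and that Γ_{c+1}G is (d+1)-connected. It follows that the groups πᵢG are finitely generated ℤₚ-modules. So BG is simply connected and p-complete.

Every nilpotent model is G/Γ_{c+1}G for some free model G. To see this, lift the generators in order of degree. At each stage the attaching cycle lifts to a Moore chain. The boundary of that chain is a cycle in Γ_{c+1}, and it bounds there. So the lift can be corrected to a cycle.

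**Step 2: cohomology.** For a finitely generated torsion-free nilpotent pro-p group, discrete and continuous mod p cohomology agree. This follows from the case of ℤₚ by induction on central extensions. The spectral sequence Hᵗ(G_s) ⇒ H^{s+t}(BG) then gives, for a nilpotent model,

$$H^*(BG)=\operatorname*{colim}_j H^*\big(B(G/G^{p^j})\big).\tag{8}$$

For a free model, Step 1 shows that H^*(BG) is the colimit of the groups H^*(B(G/Γ_jG)). The colimit of their spectral sequences starts with the continuous cohomology of the free pro-p groups G_s. This vanishes above degree one, and in degree one it is dual to G_s/ΦG_s.

Hence ι is an isomorphism for a free model. By Step 1, it is an isomorphism through degree d for a nilpotent model.

**Step 3: A is realizable if and only if a good nilpotent model exists.** A good nilpotent model lifts to a good free model G, and then BG realizes A.

Conversely, let X realize A. Since H₁(X;𝔽ₚ) = 0, its p-completion is simply connected and has the same cohomology [BK, VII.3.2]. Replace X by this completion. Its homotopy groups are finitely generated ℤₚ-modules.

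Suppose inductively that we have a free model G on the generators with |β| ≤ j, and a map BG → X pulling back each such β to ι(β). The relative mod p homology vanishes through degree j. By the relative Hurewicz theorem and Nakayama's lemma, the pair is j-connected, and

$$\pi_{j+1}(X,BG)\to H_{j+1}(X,BG;\mathbb F_p)=H_{j+1}(X;\mathbb F_p)$$

is onto.

Lift the dual basis of A^{j+1}, and represent the boundaries of the lifts by Moore cycles of G. These cycles lie in ΦG, because their mod p Hurewicz images vanish. Use them as the faces d₀g_β of new generators, obtaining a free model G′.

Adjoining the same generators as discrete free generators attaches (j+1)-cells to BG, and the chosen lifts extend the map to X over these cells. By Step 2, the map from this space to BG′ is a mod p homology equivalence. Since X is p-complete, the map extends up to homotopy over BG′. The induction ends with a good free model, whose nilpotent quotient is also good.

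**Step 4: the algorithm.** In Hall coordinates, a finitely generated free nilpotent pro-p group is a power of ℤₚ. Multiplication and exponentiation are given by computable rational polynomials [Ha].

A nilpotent model is specified by the coordinates of the finitely many elements d₀g_β. The simplicial identities are polynomial equations in these coordinates, and the Frattini condition is a congruence. So the nilpotent models form an explicitly defined compact subset of a power of ℤₚ.

For each j, the finite simplicial group G/G^{p^j}, through degree d+1, depends only on the coordinates modulo a computable power of p. The first-order theory of ℤₚ is decidable, by Ax–Kochen and Ershov [AK]. We can therefore list exactly those finite simplicial groups that arise from models. For each of them we can compute the cohomology of its classifying space through degree d, with products and Steenrod operations.

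Say that level j *settles* G if, in this cohomology, the span of the classes ι(β) is closed under products and Steenrod operations through degree d. These classes are linearly independent by Step 2. So a level that settles G determines the structure constants of H^{≤d}(BG), and hence whether G is good.

By (8), every model is settled at some level. It is then settled at all higher levels, and so are all sufficiently close models. By compactness, a single level settles every model.

Try j = 1, 2, … until every group on the list is settled. By Step 3, A is realizable if and only if its table of structure constants occurs on that list. ∎
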